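\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{para}[thm]{}
\newtheorem{rem}[thm]{Remarks}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Pp}{\mathbb P}
\newcommand{\cN}{\mathcal N}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\wt}{\widetilde}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Lie}{Lie}
\def\prf{\smallskip\noindent{\it Proof}. }
\title{Multipliers and descent in algebraic dynamics}
\author{Claude}
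\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Introduction}

Chatzidakis and Hrushovski \cite{CH1,CH2} showed that a fixed-field-free algebraic dynamics in characteristic $0$ descends to a subfield $k$ if it is dominated by a dynamics defined over $k$. This paper gives, for polarized dynamics, a criterion for descent which can be read off the dynamics itself. If a dynamics descends to an algebraically closed field $k$, the multipliers of its periodic points lie in $k$. On $\Pp^1$, McMullen's rigidity theorem \cite{McM} says that the converse holds except for Latt\`es maps. We prove the corresponding theorem in every dimension: the moduli of abelian varieties are the only obstruction.

A {\em polarized dynamics} is a normal complex projective variety $X$ with an endomorphism $f$ such that $f^*L\simeq L^d$ for some ample $L$ and some $d\geq2$. We allow $X$ to be a point. We write $\mu$ for the measure of maximal entropy. The dynamics {\em descends to $k$} if it is isomorphic to one defined over $k$.

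A {\em cover} of $(X,f)$ is a polarized dynamics $(X',f')$ with a finite surjective map $\rho:X'\to X$ such that $\rho f'=f^m\rho$ for some $m\geq1$. We call $(X,f)$ a {\em group extension} of the polarized dynamics $(Y,\bar f)$ if a nontrivial torus or abelian variety $G$ acts faithfully on $X$, with
\[ f(a\cdot x)=\tau(a)\cdot f(x)\quad\text{for an isogeny }\tau:G\to G, \]
and $(Y,\bar f)$ is the induced dynamics on a birational model of $X/G$. An {\em analysis} of $X$ is a sequence of polarized dynamics $X=X_0,X_1,\ldots,X_s$, with $s\geq0$, such that for each $j<s$ some cover of $X_j$ is a group extension of $X_{j+1}$. Here is the main result.

\bigskip\noindent
{\bf Theorem \ref{main}} {\em Let $(X,f)$ be a polarized dynamics, and $k$ an algebraically closed subfield of $\C$. The following are equivalent.
\begin{itemize}
\item[\rm(a)] For some dense Zariski open $U\subset X_{\rm reg}$, we have $\det Df^m(p)\in k$ whenever $p\in U\cap\supp\mu$ is a repelling fixed point of an iterate $f^m$.
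\item[\rm(b)] For some dense Zariski open $U\subset X_{\rm reg}$, all eigenvalues of $Df^m(p)$ lie in $k$ whenever $p\in U$ is a fixed point of an iterate $f^m$.
\item[\rm(c)] $(X,f)$ has an analysis whose last term descends to $k$.
\end{itemize}
Given an analysis as in {\rm(c)}, $(X,f)$ descends to $k$ if and only if all the abelian varieties occurring in it descend to $k$.}

\bigskip
An algebraic family of endomorphisms of $\Pp^N$ is {\em stable}, in the sense of Berteloot, Bianchi and Dupont \cite{BBD}, if the sum of the Lyapunov exponents is a pluriharmonic function of the parameter. Equivalently, the critical divisor has canonical height zero over the function field of the base \cite{GV}. Gauthier and Vigny, in their work on the dynamical Northcott property, ask whether stable families satisfy a rigidity theorem when $N>1$ \cite[Introduction]{GV}. We obtain the following answer.

\bigskip\noindent
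{\bf Theorem \ref{families}} {\em Let $(f_t)_{t\in S}$ be an algebraic family of endomorphisms of $\Pp^N$ of degree $d\geq2$, with $S$ smooth and irreducible. Let $k\subset\C$ be a countable algebraically closed field of definition, and let $t_0\in S(\C)$ be generic over $k$.
\begin{enumerate}
\item The family is stable if and only if $(\Pp^N,f_{t_0})$ has an analysis whose last term descends to $k$.
\item In that case, either all the $f_t$ are conjugate, or the analysis involves an abelian variety which does not descend to $k$.
\end{enumerate}}

\medskip
A consequence is the algebraic form of Thurston's rigidity theorem \cite{DH} in all dimensions. A post-critically finite endomorphism of $\Pp^N$ is conjugate to one defined over $\overline\Q$, unless it has an analysis involving an abelian variety with transcendental moduli (Corollary \ref{pcf}).

We make three comments on earlier work.

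\smallskip
{\bf 1.} For $N>1$, the closest result we know is due to Gauthier, Taflin and Vigny \cite{GTV}: the multiplier spectrum is {\em generically} finite on the moduli space of endomorphisms of $\Pp^N$, and post-critically finite maps are not Zariski dense. This leaves open what happens on proper subvarieties of the moduli space. Ingram \cite{In} proved rigidity within a special class of post-critically finite maps.

\smallskip
{\bf 2.} The groups are produced by Theorem \ref{group}, which involves no parameters. It says that if $f$ preserves a rational divergence operator along some nonzero distribution, then some cover of $(X,f)$ is a group extension. Related structure theorems are known for maps which are \'etale in codimension one \cite{NZ}, for log Calabi--Yau pairs \cite{MYY}, and for invariant foliations on surfaces \cite{FP}.

\smallskip
{\bf 3.} Several ideas in the proof come from elsewhere. The use of periodic data on a repeller, with its dichotomy between linear and nonlinear systems, goes back to Liv\v sic \cite{Li} and Sullivan \cite{Su}. Ji and Xie \cite{JX} used it to reprove McMullen's theorem on $\Pp^1$. Siu's theorem is used in \cite{DFG} to show that a local analytic object is algebraic. Descent by derivations is Buium's method \cite{Bu}. The flatness criterion in Lemma \ref{forms}(2) is that of \cite{Ra,CP}.

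\bigskip
Section 1 fixes notation and translates descent into the existence of invariant derivations. In section 2 we show that condition (a) yields either descent or an invariant divergence. Section 3 constructs the groups. The two theorems stated above are proved in section 4.

\section{Preliminaries on polarized dynamics}

\para{\bf Notation}. Throughout, $k\subset\C$ is algebraically closed, and $(X,f)$ is a polarized dynamics of dimension $n\geq1$, with $f^*L\simeq L^d$ and $L$ very ample. The map $f$ is finite of degree $d^n$. No iterate fixes a curve pointwise, so if $(X,f)$ is defined over $k$ then so are its periodic points. Divisors are Weil divisors, $(u)$ is the divisor of the function $u$, and $\deg Z=Z\cdot L^{n-1}$. Thus $f^*$ multiplies degrees by $d$, and $f_*$ multiplies them by $d^{n-1}$.

Fix a finite morphism $z:X\to\Pp^n$ with $z^*\mathcal O(1)=L$. Its affine coordinates $z_1,\ldots,z_n$ are local coordinates on a dense Zariski open set. Polydiscs and derivatives refer to these coordinates. Put $\omega=dz_1\wedge\dots\wedge dz_n$, and define $J\in\C(X)$ by $f^*\omega=J\omega$.

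If $(f^m)^*$ extends to an endomorphism of a finite extension of $\C(X)$, then the normalization of $X$ in this extension is a cover, polarized by the pullback of $L$.

\para\label{exc}{\bf Exceptional divisors}. A prime divisor $D$ is {\em exceptional} if only finitely many prime divisors are sent to $D$ by iterates of $f$. A finite set of prime divisors which is closed under taking preimages is permuted by $f$, and each of its members has a single preimage. Comparing degrees, an exceptional divisor satisfies $(f^m)^*D=d^mD$ for some $m\geq1$. So its cycle contains a ramified divisor, and there are finitely many exceptional divisors. A divisor is exceptional if and only if its image is.

\para\label{heights}{\bf Heights of algebraic functions}. Let $\rho:X'\to X$ be finite and surjective, with $X'$ normal. The {\em normalized degree} of a divisor $Z$ on $X'$ is $Z\cdot(\rho^*L)^{n-1}/\deg\rho$. For $u\in\C(X')$, let $\hgt(u)$ be the normalized degree of its polar divisor. This is the usual height on the algebraic closure of $\C(X)$. Sums, products and quotients of functions of bounded height have bounded height.

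Let $\partial$ be a derivation of $\C(X)$ which preserves $\C$, and extend it to $\C(X')$. If $r$ is the normalized degree of the ramification divisor of $\rho$, then
\begin{equation}\label{htder}
\hgt(\partial u)\leq 2\hgt(u)+r+C_\partial .
\end{equation}
Indeed, consider a divisor of ramification index $e$ above a divisor at which $\partial$ is regular. If $u$ has a pole of order $l\geq0$ there, then $\partial u$ has a pole of order at most $2l+e-1$. The poles of $\partial$ on $X$ contribute the constant $C_\partial$.

For $\rho=f^m$, the normalized degree is $d^{-m}\deg$. If $R$ is the ramification divisor of $f$, that of $f^m$ is $\sum_{j<m}(f^j)^*R$. Hence $r\leq\deg R$ for every $m$.

\begin{lem}\label{class} Let $P$ be the Picard variety of a desingularization $\wt X$ of $X$.
\begin{enumerate}
\item $P(\C)$ embeds in $\Cl(X)$, and $f^*$ acts on it by an endomorphism of $P$ whose eigenvalues have modulus $\sqrt d$.
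\item If $Z$ is a $\Q$-divisor with $f^*Z\sim_\Q Z$, then $Z\sim_\Q0$.
\end{enumerate}
\end{lem}

\prf (1) A numerically trivial divisor contracted by $\wt X\to X$ is zero, whence the embedding. The action of $f^*$ is dual to the action of $f$ on the Albanese variety of $\wt X$. It multiplies by $d$ the positive definite form $\int i\eta\wedge\bar\eta\wedge c_1(L)^{n-1}$ on holomorphic $1$-forms.

(2) A prime divisor of degree $a$ lies in the pullback by $z$ of a hypersurface of degree at most $a$. So the numerical class of its strict transform has norm $O(a)$. Now $Z\sim_\Q d^{-nm}f^m_*Z$, which is a difference of effective divisors of degree $O(d^{-m})$. Hence the strict transform of $Z$ is numerically trivial modulo the divisors contracted by $\wt X\to X$. A multiple of $Z$ therefore defines a point of $P(\C)$, and this point is torsion by (1). \qed

\para\label{mu}{\bf The measure of maximal entropy}. The forms $d^{-m}(f^m)^*c_1(L)$ converge to a positive current $T$ with continuous potentials, and $\mu=T^n/(L^n)$. A cover map sends the measure of the cover to $\mu$. We use the following facts; see \cite{BD} for $\Pp^n$, and \cite{Gu}, applied on $\wt X$, in general.
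\begin{enumerate}
\item $\mu$ is ergodic and $f^*\mu=d^n\mu$. In particular $\supp\mu$ is totally invariant.
\item $\mu$ gives no mass to pluripolar sets, and $\log|u|\in L^1(\mu)$ for $u\in\C(X)^\times$.
\item The Lyapunov exponents of $\mu$ are positive.
\item For Lebesgue almost every $x$, the sets $f^{-m}(x)$ equidistribute to $\mu$.
\end{enumerate}

\para\label{der}{\bf Derivations}. Let $\delta$ be a derivation of $\C$. A {\em $\delta$-structure} on $(X,f)$ is a derivation of $\C(X)$ which extends $\delta$ and commutes with $f^*$.

We also write $\delta$ for the extension to $\C(X)$, and to its algebraic extensions, which kills $z_1,\ldots,z_n$. Define a rational self-map of $X\times\C^n$ by
\[ F(x,w)=\bigl(f(x),\ Df(x)w+b(x)\bigr),\qquad b=\delta(z\circ f). \]
Then $\delta+\sum v_j\,\partial/\partial z_j$ is a $\delta$-structure if and only if $F$ preserves the graph of $v$.

\begin{lem}\label{regular} Let $\partial$ be a derivation of $\C(X)$ which preserves $\C$, with $\partial f^*=cf^*\partial$ for some $c\in\C^\times$. Then $\partial$ preserves $\mathcal O_X$.
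\end{lem}

\prf If $\partial$ preserves the local ring of a prime divisor $D$, it preserves that of $f(D)$. So the finitely many poles of $\partial$ are exceptional. Suppose that $(f^m)^*D=d^mD$, and put $o=\inf_{u\neq0}(\ord_D\partial u-\ord_Du)>-\infty$. Testing on the functions $u\circ f^m$ gives $o\leq d^mo$. Hence $o\geq0$, and $D$ is not a pole. We conclude by normality. \qed

\begin{prop}\label{crit}
\begin{enumerate}
\item Suppose that an iterate of $F$ preserves an irreducible $n$-dimensional subvariety $Z\subset X\times\C^n$ which dominates $X$. Then $(X,f)$ has a $\delta$-structure.
\item $(X,f)$ descends to $k$ if and only if it has a $\delta$-structure for every $k$-derivation $\delta$ of $\C$.
\item A cover of $(X,f)$ descends to $k$ if and only if $(X,f)$ does. If $(X,f)$ admits a dominant, generically finite, equivariant rational map to a rational dynamics defined over $k$, then $(X,f)$ descends to $k$.
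\end{enumerate}
\end{prop}

\prf (1) Let $Z'$ be the union of the finitely many images of $Z$ under the iterates of $F$. For general $x$, the affine bijection $F(x,\cdot)$ sends the fibre $Z'_x$ into $Z'_{f(x)}$. These finite sets have the same cardinality. So their barycentres form an invariant rational section.

(2) The condition is clearly necessary. Conversely, write $(X,f)$ as the fibre, at a $k$-generic point $t_0$, of a projective family over a smooth $k$-variety $S$. Extend a $k$-derivation of $k(t_0)$ to $\C$, and take a corresponding $\delta$-structure. It is regular by Lemma \ref{regular}. Composing with a $k(t_0)$-linear projection $\C\to k(t_0)$, we obtain one defined over $k(t_0)$. Thus, after shrinking $S$, a frame of vector fields on $S$ lifts to vector fields on the total space which commute with the dynamics. By properness, their flows identify $(X,f)$ with all nearby fibres. Some of these lie over $k$-points.

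(3) A $\delta$-structure extends uniquely to a finite field extension, and by uniqueness the extension commutes with any lift of an iterate of $f$. This gives the second assertion and one direction of the first. For the other direction, let $\partial$ be a $\delta$-structure on a cover $\rho:X'\to X$. Apply (1) to the closure of the image of $(\rho,\partial(z\circ\rho))$. \qed

\section{From multipliers to divergences}

\para{\bf Definition}. For a rational vector field $\xi$, put $f^*\xi=(Df)^{-1}(\xi\circ f)$. An {\em invariant divergence} on $(X,f)$ is a nonzero $\C(X)$-vector space $\cN$ of rational vector fields with $f^*\cN\subset\cN$, together with an additive map $\dv:\cN\to\C(X)$ such that
\[ \dv(u\xi)=u\dv\xi+\xi(u),\qquad \dv(f^*\xi)=(\dv\xi)\circ f. \]
Its {\em rank} is $\dim\cN$. An invariant divergence pulls back to covers, and restricts to nonzero invariant subspaces.

\para{\bf Branches}. Fix a derivation $\delta$ of $\C$. A {\em branch of depth $m$} is a holomorphic local inverse $g$ of $f^m$, with source and target in the locus where the $z_j$ are coordinates. The functions $z_j\circ g$ and $j_g=g^*\omega/\omega$ are algebraic over $\C(X)$. Put
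\[ \alpha_g=dj_g/j_g,\qquad \theta_g=\delta j_g/j_g, \]
\[ \wt g(x,w)=\bigl(g(x),\ Dg(x)w+\delta(z\circ g)(x)\bigr),\qquad S_g(x,w)=\theta_g(x)+\alpha_g(x)w. \]
For a point $x$, let $\delta x=(\delta(z_j(x)))_j\in\C^n$. If the algebraic function $u$ is holomorphic near $x$, then so is $\delta u$, and
\[ \delta(u(x))=(\delta u)(x)+du(\delta x),\qquad \delta(u\circ g)=(\delta u)\circ g+(du\circ g)\,\delta(z\circ g). \]
These identities hold for polynomials in $z$, and extend by uniqueness of derivations in \'etale extensions. They give $F^m\circ\wt g={\rm id}$, $\wt{g\circ h}=\wt g\circ\wt h$, and
\begin{equation}\label{chain}
\begin{gathered}
S_{g\circ h}=S_g\circ\wt h+S_h,\\
\wt g(x,\delta x)=(g(x),\delta(g(x))),\qquad S_g(x,\delta x)=\delta(j_g(x))/j_g(x).
\end{gathered}
\end{equation}
Finally, let $\dv_\omega$ be the divergence with respect to $\omega$. For a $1$-form $\alpha$ and a vector field $\xi$ on the target of $g$,
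\begin{equation}\label{divid}
\dv_\omega(g^*\xi)+(\alpha_g+g^*\alpha)(g^*\xi)=\bigl(\dv_\omega\xi+\alpha(\xi)\bigr)\circ g .
\end{equation}

We will work with a set $\cL$ of branches of positive depth which send a polydisc $\Omega$ into itself. Its members are called {\em loops}, and their finite compositions {\em words}. A {\em past} is a sequence $i=(\gamma_1,\gamma_2,\ldots)$ of loops. It determines for each $m$ a branch $g_{i,m}$ of depth $m$ on $\Omega$: apply the appropriate iterate of $f$ to $\gamma_l\circ\dots\circ\gamma_1$, with $l$ large. A {\em cylinder} is the set of pasts with a given initial segment, and pasts are topologized by the cylinders.

\begin{lem}\label{loops} Let $U\subset X$ be a dense Zariski open set. There are a polydisc $\Omega\subset U$, a polydisc $\wt\Omega=\Omega\times W\subset\Omega\times\C^n$, and a set of loops on $\Omega$, with the following properties.
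\begin{enumerate}
\item For every loop $\gamma$, the map $\wt\gamma$ is $\frac12$-Lipschitz on $\wt\Omega$, with image in a fixed compact subset of $\wt\Omega$.
\item As $m\to\infty$, the forms $dS_{g_{i,m}}$ converge uniformly on $\wt\Omega$, and uniformly in $i$.
\item For each cylinder there is $c>0$ such that, for all $m$, its pasts give at least $cd^{nm}$ distinct branches $g_{i,m}$.
\item The points which lie in sets $\gamma(\Omega)$ of arbitrarily small diameter, with $\gamma$ a loop, form a set of positive $\mu$-measure.
\end{enumerate}
\end{lem}

\prf We apply to $F$ the usual construction of inverse branches (compare \cite{BD}). Let $\hat\mu$ be the invariant lift of $\mu$ to the space of two-sided orbits $(x_j)_{j\in\Z}$. Given $x_0$, the point $x_{-m}$ is uniformly distributed in $f^{-m}(x_0)$. Call a sequence {\em tempered} if it is $O(e^{\eps|j|})$ for every $\eps>0$. By \ref{mu}(2) and Birkhoff's theorem, any given rational function is tempered along almost every orbit. By \ref{mu}(3) and Oseledets' theorem, there is $\chi>0$ such that, along almost every orbit,
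\[ \|(Df^l(x_j))^{-1}\|\leq C_je^{-\chi l}\qquad(l\geq0), \]
with $C_j$ tempered. Hence $w_j=-\sum_{l\geq0}(Df^{l+1}(x_j))^{-1}b(x_{j+l})$ converges and is tempered. The points $\wt x_j=(x_j,w_j)$ form an orbit of $F$.

Let $H_j$ be the local inverse of $F$ sending $\wt x_{1-j}$ to $\wt x_{-j}$, in coordinates centred at these points, and let $A_j=DH_j(0)$. The matrix $A_j$ is block triangular. Both diagonal blocks equal $Df(x_{-j})^{-1}$, and the third block is tempered. So, for $0<\eps<\chi/4$, there is $C$ such that $H_j$ is defined for $|y|\leq e^{-\eps j}/C$, and
\[ |H_j(y)-A_jy|\leq Ce^{\eps j}|y|^2,\qquad \|A_j\cdots A_{l+1}\|\leq Ce^{\eps j-\chi(j-l)}. \]
The points $y_j=H_j(y_{j-1})$ satisfy
\[ y_j=A_j\cdots A_1y_0+\sum_{l=1}^jA_j\cdots A_{l+1}\bigl(H_l(y_{l-1})-A_ly_{l-1}\bigr). \]
By induction, $|y_j|\leq2Ce^{-(\chi-\eps)j}|y_0|$ for all $j$, provided $y_0$ is small.

Let $g_m$ be the branch sending $x_0$ to $x_{-m}$. The function $S_{g_m}-S_{g_{m-1}}$ is the composition with $\wt g_m$ of the fixed rational function $-(\delta J+dJ(w))/J$. Decrease $\chi$ and use Cauchy's estimates. For almost every orbit we get $r$ and $C$ such that $\wt g_m$ and $S_{g_m}-S_{g_{m-1}}$ are defined and $Ce^{-\chi m}$-Lipschitz on the polydisc of radius $r$ about $\wt x_0$. We may assume that this polydisc lies over $U$.

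Choose a set $\mathcal B$ of orbits, of positive measure, on which $r$ and $C$ are constant and $\wt x_0$ stays in one polydisc of radius $r/10$. Let $\wt\Omega$ be the concentric polydisc of radius $r/2$. Choose $m_0\geq1$ with $Ce^{-\chi m_0/2}\leq1/10$. The loops are the branches $g_m$, $m\geq m_0$, along orbits in $\mathcal B$ whose shift by $-m$ is also in $\mathcal B$.

Assertion (1) is clear. By (\ref{chain}), $S_{g_{i,m}}-S_{g_{i,m-1}}$ is $Ce^{-\chi m/2}$-Lipschitz for every past $i$, which gives (2).

Almost every orbit in $\mathcal B$ returns to $\mathcal B$ infinitely often in both directions. The forward returns give (4). The backward returns show that its branches $g_m$ are the $g_{i,m}$ of some past $i$. By Fubini's theorem, for some $x_0$ these orbits have conditional measure $c>0$. They therefore give at least $cd^{nm}$ branches of depth $m$. Prefixing a word, we obtain (3). \qed

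\bigskip
Fix these data. For each past $i$, write the limit in (2) as $dS_i$, where $S_i(x,w)=\theta_i(x)+\alpha_i(x)w$, and $\theta_i$ is defined up to a constant. The holomorphic forms $\alpha_i$ and $d\theta_i$ on $\Omega$ depend continuously on $i$. If $\gamma i$ is the past obtained by prefixing the word $\gamma$, then
\begin{equation}\label{prefix}
\alpha_{\gamma i}=\alpha_\gamma+\gamma^*\alpha_i .
\end{equation}
A {\em differential expression} $R(i_1,\ldots,i_q)$ is a quotient of two polynomials over $\C$ in the coefficients of $\alpha_{i_1},d\theta_{i_1},\ldots,\alpha_{i_q},d\theta_{i_q}$ and their partial derivatives. It is {\em defined} at a tuple of pasts if its denominator does not vanish identically on $\Omega$.

\begin{lem}\label{alg} Let $u$ be meromorphic on $\Omega$. Suppose that a differential expression $R$ is defined at some tuple of pasts, and equals $u$ at every tuple where it is defined. Then $u$ is algebraic over $\C(X)$.
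\end{lem}

\prf For a branch $g$ of depth $m$ we have $j_g^{-1}=\prod_{l<m}J\circ f^l\circ g$. So $\hgt(j_g)\leq\hgt(J)\sum_{l\geq1}d^{-l}$. By (\ref{htder}), each fixed partial derivative of $\theta_g$, or of a coefficient of $\alpha_g$, has height bounded independently of $g$ and $m$. Hence the algebraic functions $R(g_1,\ldots,g_q)$ have bounded height.

Let $(g_1,\ldots,g_q)$ range over all tuples of germs of branches of depth $m$, at a general point, for which $R$ is defined. The resulting family of functions is stable under conjugation over $\C(X)$. The sum of their graphs, pushed forward by $z$, is an effective divisor $\Gamma_m$ on $\Pp^n\times\Pp^1$ of degree $O(d^{nmq})$. A subsequence of $d^{-nmq}[\Gamma_m]$ converges to a closed positive current $\Gamma$.

Choose an open set $\Omega'\subset\Omega$ and a product of cylinders on which the denominator of $R$ is bounded away from zero. By Lemma \ref{loops}(2) and (3), over $\Omega'$ the divisor $\Gamma_m$ contains at least $cd^{nmq}$ graphs, counted with multiplicity, which converge uniformly to the graph of $u$. So $\Gamma$ has Lelong number at least $c$ along that graph. By Siu's theorem \cite{De}, the points with Lelong number at least $c$ form a proper algebraic subset of $\Pp^n\times\Pp^1$. \qed

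\begin{lem}\label{livsic} Assume that condition {\rm(a)} of Theorem \ref{main} holds on $U$, and that $\delta$ kills $k$. There is a compact set $\wt\Lambda\subset\wt\Omega$, mapped into itself by all $\wt\gamma$, on which all the functions $S_i-S_j$ are constant. Its projection $\Lambda\subset\Omega$ has $\mu(\Lambda)>0$.
\end{lem}

\prf The fixed point $p$ of a word $\gamma$ is a repelling periodic point of $f$ in $U$. It lies in $\supp\mu$, because $\Omega$ meets this closed and totally invariant set. So $j_\gamma(p)\in k$. The affine contraction $\wt\gamma(p,\cdot)$ has a unique fixed point, which is $\delta p$ by (\ref{chain}). Thus $S_\gamma$ vanishes at the fixed point of $\wt\gamma$.

Fix a loop $\gamma_0$, and let $P$ be the fixed point of $\wt\gamma_0$. Since $S_{\gamma_0}(P)=0$, the functions $S_{\gamma_0^l}$ converge uniformly to a function $\Theta$. Let $h$ be a word. The fixed point $P_l$ of $\wt\gamma_0^{\,l}\circ\wt h$ tends to $P$, and $S_{\gamma_0^l}(\wt hP_l)+S_h(P_l)=0$. Hence $\Theta(\wt hP)=-S_h(P)$.

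Let $\wt\Lambda$ be the closure of the set of points $\wt hP$. Comparing the last identity for $h$ and for $\gamma\circ h$, we find that $S_\gamma=\Theta-\Theta\circ\wt\gamma$ on $\wt\Lambda$, for every word $\gamma$. Along a past, the diameter of $\wt\gamma(\wt\Omega)$ tends to zero. So $S_i-\Theta$ is constant on $\wt\Lambda$. Finally, $\Lambda$ is closed and meets every $\gamma(\Omega)$, so it contains the set of Lemma \ref{loops}(4). \qed

\begin{thm}\label{dichotomy} Assume that $(X,f)$ satisfies condition {\rm(a)} of Theorem \ref{main}. Then either $(X,f)$ descends to $k$, or some cover has an invariant divergence.
\end{thm}

\prf Assume that no cover has an invariant divergence, and let $\delta$ be a $k$-derivation of $\C$. By Proposition \ref{crit}, it is enough to find a $\delta$-structure. We use the notation above, with $U$ given by (a).

\medskip\noindent
{\bf Claim 1}. The forms $\alpha_i-\alpha_j$ span the cotangent space at a general point of $\Omega$.

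\smallskip
Let $\cA(x)$ be the affine span of the covectors $\alpha_i(x)$, and let $s$ be its generic dimension. Ratios of Pl\"ucker coordinates of $\cA$ are computed by the same formula from any $s+1$ affinely independent $\alpha_i$. They are algebraic by Lemma \ref{alg}. Let $Z$ be the Zariski closure of the graph of $\cA$. It is irreducible and generically finite over $X$.

Let $\gamma$ be a loop of depth $m$. By (\ref{prefix}) and equality of dimensions, $\alpha_\gamma+\gamma^*\cA=\cA$. So $Z$ is preserved by the rational map $(x,A)\mapsto(f^m(x),\alpha_g+g^*A)$, where $g$ is the local inverse of $f^m$ with value $x$. Thus $\C(Z)$ defines a cover on which $\cA$ is single-valued and invariant.

If $s<n$, let $\cN$ be the annihilator of the direction of $\cA$. For $\xi\in\cN$ put $\dv\xi=\dv_\omega\xi+\alpha(\xi)$, with any $\alpha\in\cA$. By (\ref{divid}) this is an invariant divergence, contrary to our assumption. This proves the claim.

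\medskip
Choose pasts $i_0,\ldots,i_n$ such that the forms $\eta_l=\alpha_{i_l}-\alpha_{i_0}$, $1\leq l\leq n$, are independent outside a proper analytic subset $\Sigma\subset\Omega$. Let $\xi_1,\ldots,\xi_n$ be the dual meromorphic frame.

\medskip\noindent
{\bf Claim 2}. If $\xi$ is a meromorphic vector field on $\Omega$ and all the functions $(\alpha_i-\alpha_j)(\xi)$ are constant, then $\xi=0$.

\smallskip
Such fields form a subspace $\mathfrak a$ of $\bigoplus\C\xi_l$. Let $\gamma$ be a word and $\xi\in\mathfrak a$. By (\ref{prefix}), the field $\gamma_*\xi$ on $\gamma(\Omega)$ has the same property, so it is the restriction of an element of $\mathfrak a$. Thus $\gamma_*$ acts on $\mathfrak a$.

Suppose that the fixed point $p$ of $\gamma$ is not in $\Sigma$. Evaluation at $p$ is injective on $\mathfrak a$, and carries $\gamma_*$ to $D\gamma(p)$. Hence $\gamma_*^l\xi\to0$ in $\mathfrak a$. Let $i$ be the periodic past $\gamma\gamma\gamma\ldots$, and write $\dv_i\xi=\dv_\omega\xi+\alpha_i(\xi)$. By (\ref{divid}) and (\ref{prefix}), near $p$,
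\[ \dv_i\xi=(\dv_i\gamma_*^l\xi)\circ\gamma^l\longrightarrow0. \]
So $\alpha_i(\xi)=-\dv_\omega\xi$.

The pasts $i$ of this kind are dense. Indeed $\Lambda\not\subset\Sigma$, so some word has image disjoint from $\Sigma$, and we can append it to any given initial segment. Therefore $\alpha_i(\xi)$ does not depend on $i$, and $\xi=0$ by Claim 1.

\medskip
Put $\theta'_i=\theta_i-\theta_{i_0}$. By Lemma \ref{livsic}, $\theta'_{i_l}(x)+\eta_l(w)$ takes a constant value $c_l$ on $\wt\Lambda$. Define a meromorphic vector field $v=\sum y_l\xi_l$ by $y_l=c_l-\theta'_{i_l}$. Outside $\Sigma$, the set $\wt\Lambda$ lies on the graph of $v$. A meromorphic identity which holds $\mu$-almost everywhere on $\Lambda$ holds on $\Omega$. It follows that every $\wt\gamma$ preserves the graph of $v$, and that $\theta'_i+(\alpha_i-\alpha_{i_0})(v)$ is constant for every past $i$.

Write $\alpha_i-\alpha_{i_0}=\sum_la_{il}\eta_l$. Differentiate repeatedly the identity $\theta'_i+\sum_la_{il}y_l={\rm const}$, and substitute $dy_l=-d\theta'_{i_l}$. For every multi-index $\beta\neq0$ we obtain
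\begin{equation}\label{linear}
\sum_l(\partial^\beta a_{il})\,y_l=R_\beta(i_0,\ldots,i_n,i),
\end{equation}
where $R_\beta$ is a differential expression. At a point outside $\Sigma$, the vectors $(\partial^\beta a_{il})_l$ span $\C^n$ as $i$ and $\beta\neq0$ vary. Otherwise some nonzero $e\in\C^n$ would make all the functions $\sum_le_la_{il}$ constant, and $\sum e_l\xi_l$ would contradict Claim 2.

So we can solve $n$ of the equations (\ref{linear}) by Cramer's rule. This gives each coordinate of $v$ as a differential expression in $2n+1$ pasts; we include $\det(\eta_1,\ldots,\eta_n)$ in its denominator. The same formula gives $v$ at every tuple where it is defined, since we only used that $\theta_i-\theta_j+(\alpha_i-\alpha_j)(v)$ is constant for all $i,j$. By Lemma \ref{alg}, $v$ is algebraic. The Zariski closure of its graph is preserved by $F^m$, where $m$ is the depth of any loop. Proposition \ref{crit}(1) applies. \qed

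\section{From divergences to groups}

\para{\bf Norms}. Let $\cN$ be a finite-dimensional $\C(X)$-vector space. A {\em norm} on $\cN$ at a prime divisor $D$ is a function which, in some basis, has the form
\[ \nu\Bigl(\sum u_l\xi_l\Bigr)=\min_l(\ord_Du_l+a_l),\qquad a_l\in\Q. \]
Let $X'\to X$ be finite, and $D'$ a prime divisor above $D$ with ramification index $e$. Then $\nu$ has a canonical {\em extension} to a norm on $\cN\otimes\C(X')$ at $D'$, with weights $ea_l$. The extension determines $\nu$.

\begin{lem}\label{norms} Let $(\cN,\dv)$ be an invariant divergence. There are norms $\nu_D$ on $\cN$, one for each prime divisor, such that:
\begin{enumerate}
\item for all but finitely many $D$, $\nu_D$ is the usual order of vanishing $\ord_D$ of vector fields;
\item if $f(D')=D$, then $f^*$ identifies the extension of $\nu_D$ along $f$ with $\nu_{D'}$.
\end{enumerate}
\end{lem}

\prf Suppose that $f^m(D')=D$, with ramification index $e$. Take any local coordinates $(t,y)$ at a general point of $D$, with $D=\{t=0\}$. In suitable coordinates at the source, $f^m$ is $(t',y)\mapsto(t'^e,y)$. It pulls back the frame $t\partial_t,\partial_y$ to $\frac1et'\partial_{t'},\partial_y$.

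For exceptional $D$, let $\nu_D$ be the order of vanishing in the frame $t\partial_t,\partial_y$. Then (2) holds.

Let $D$ be non-exceptional. If $\cN$ is tangent to $D$, it has a local frame of fields $a\,t\partial_t+\sum b_j\partial_{y_j}$ whose $\partial_y$-parts are independent along $D$. The pullback of this frame has the same form. So $\cN$ is tangent to $D'$, and $\nu_D=\ord_D$ satisfies (2).

Suppose finally that $\cN$ is transverse to $D$. Choose a uniformizer $t\in\C(X)$ at $D$, and $\zeta\in\cN$ regular at $D$ with $\zeta(t)=1$. Take coordinates in which $\zeta=\partial_t$. We see that $\cN$ is transverse to all preimages of $D$. Let $\Sigma$ be a finite set of prime divisors outside which $\dv$ sends regular fields to regular functions. Since $D$ is not exceptional, there are $m\geq0$ and $D'\notin\Sigma$ with $f^m(D')=D$. If $t''\in\C(X)$ is a uniformizer at $D'$, then $(f^m)^*(t\zeta)=t''\zeta'$, where $\zeta'\in\cN$ is regular and $\zeta'(t'')=1/e$ on $D'$. Therefore
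\[ \dv(t\zeta)\circ f^m=t''\dv\zeta'+\zeta'(t'')=1/e\quad\text{on }D'. \]
So $e$ is the same for all choices of $m$ and $D'\notin\Sigma$. For $\xi_0\in\cN$ with $\xi_0(t)=0$, put
\[ \nu_D(u\,t\zeta+\xi_0)=\min(\ord_Du+1/e,\ \ord_D\xi_0). \]
The extension of $\nu_D$ to every such $D'$ is $\ord_{D'}$. Taking $m=0$ gives (1). To check (2), extend both norms to a further preimage outside $\Sigma$. \qed

\para{\bf Positive forms}. Let $E$ be a reflexive sheaf on a normal projective variety $Y$ of dimension $n$, and let $H$ be ample on $Y$. Let $Y^\circ$ be the locus where $Y$ is smooth and $E$ is locally free. Its complement has codimension at least two. A {\em positive form} is a plurisubharmonic (psh) function $q$ on the total space of $E^*|_{Y^\circ}$ whose restriction to each fibre is a semipositive Hermitian form. By homogeneity, $\log q$ is then psh as well.

We use freely that psh functions extend across analytic sets near which they are bounded above, and across analytic sets of codimension two in normal spaces.

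\begin{lem}\label{forms}
\begin{enumerate}
\item For each positive form $q$ there is an algebraic subsheaf $E_q\subset E$ whose annihilator is $\ker q$ at almost every point. If $q\neq0$ then $E_q\neq0$.
\item Assume that $c_1(E)\cdot H^{n-1}=0$. Every positive form with $E_q=E$ is a smooth flat metric on $E^*|_{Y^\circ}$. All such forms have the same Chern connection.
\item Let $\varphi$ denote the local weights of a smooth metric on $H$. Let $q_m$ be nonzero semipositive Hermitian forms with $e^{\eps_m\varphi}q_m$ psh, where $\eps_m\to0$. After multiplication by positive constants, a subsequence converges in $L^1_{\rm loc}$ to a nonzero positive form.
\end{enumerate}
\end{lem}

\prf Choose sections $\lambda_1,\ldots,\lambda_M$ generating $E^*\otimes H^a$, for some $a$. For $q\neq0$, the function $\log q(\sum c_j\lambda_j)-\log|c|^2$ is quasi-psh on $Y\times\Pp^{M-1}$. We may pull it back to a desingularization.

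(1) Let $Z$ be the locus where $q(\sum c_j\lambda_j)^{-M}$ is not locally integrable. It is analytic by Bombieri's theorem, hence algebraic. Where $q>0$ the Lelong number is zero, so by Skoda's theorem $Z\subset\{q=0\}$; see \cite{De} for both results. On each fibre, $q^{-M}$ is not integrable near any point of the kernel. By Fubini's theorem, for almost every $y$ the fibre $Z_y$ is therefore exactly the linear space $\{q_y=0\}$. This proves (1).

(2) In a local trivialization, let $q_\eps$ be the convolution of $q$ with a radial kernel in the base variable. These are smooth metrics of seminegative Griffiths curvature, and they decrease to $q$. Hence $\log\det q$ is psh. The positive current $dd^c\log\det q$ has mass zero on almost every complete intersection curve, since $c_1(E)\cdot H^{n-1}=0$. So it vanishes.

Thus $q$ and $q^{-1}$ are locally bounded. The entries of $q$ are linear combinations of bounded psh functions, so they lie in $W^{1,2}_{\rm loc}$. Therefore $q_\eps^{-1}\partial q_\eps\to\vartheta=q^{-1}\partial q$ in $L^1_{\rm loc}$. The curvature of $q_\eps$ is bounded by a constant times its trace, which tends to zero in $L^1_{\rm loc}$. So $\vartheta$ is holomorphic. The equation $\partial q=q\vartheta$ and its conjugate show that $q$ is smooth, and its curvature $\bar\partial\vartheta$ is zero.

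If $q'$ is another such form, then $q+q'$ is flat too. So the diagonal in the flat bundle $(E^*,q)\oplus(E^*,q')$ has zero second fundamental form. This means that the two connections agree.

(3) Normalize the quasi-psh functions attached to the $q_m$ so that their supremum is $0$. By the compactness theorem for quasi-psh functions, a subsequence converges in $L^1$ to a function which is not identically $-\infty$. So the locally bounded matrices $q_m$ converge in $L^1_{\rm loc}$ to a nonzero limit. Its convolutions in the base variable are psh, and they decrease to the required representative. \qed

\begin{lem}\label{amenable} Let $V$ be a flat vector bundle on a dense Zariski open set $U\subset X_{\rm reg}$. Assume that $V$ and $f^*V$ are isomorphic as flat bundles on a smaller dense Zariski open set. Then the monodromy group of $V$ is virtually solvable.
\end{lem}

\prf Let $C$ be a very general complete intersection of $n-1$ members of $|L|$. Then $\pi_1(C\cap U)\to\pi_1(U)$ is onto. For $x\in C$, let $r_m(x)$ be the average of $\|Dg|_{T_xC}\|^2$ over the branches $g$ of depth $m$, in the Fubini--Study metric. The curve $f^{-m}(C)$ has degree $O(d^{(n-1)m})$, so $\int_Cr_m=O(d^{-m})$. Hence $\sum_mr_m$ is integrable on $C$.

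Choose based loops in $C\cap U$ which generate $\pi_1(U)$, and move them in a smooth family which is submersive at every point. By Fubini's theorem and \ref{mu}(4), we can arrange the following.
\begin{itemize}
\item The preimages of the base point $x$ equidistribute to $\mu$.
\item Each generator $c$ avoids the countably many points of $C$ over which some $f^m$ is ramified, or over which the induced isomorphism $V\simeq(f^m)^*V$ is undefined.
\item $\int_c\sum_mr_m<\infty$.
\end{itemize}
In particular, the average length of the $d^{nm}$ lifts of $c$ by $f^m$ tends to zero.

Let $\eps>0$. Choose finitely many disjoint small balls in $U$, of total $\mu$-measure greater than $1-\eps$, and a flat frame on each. A point $y\in f^{-m}(x)$ lying in one of the balls gives a basis of $V_x$, through $V_y\simeq V_x$. Give it mass $d^{-nm}$. This defines a finitely supported measure $\kappa_m$ on the set of bases of $V_x$, of mass greater than $1-\eps$ for large $m$.

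If a lift of $c$ from $y$ to $y'$ stays in one ball, the monodromy of $c$ sends the basis attached to $y$ to the basis attached to $y'$. For large $m$, this holds for all but a proportion $\eps$ of the points $y$. So $\|c\cdot\kappa_m-\kappa_m\|_1\leq2\eps$ for each generator $c$. The monodromy group acts freely on bases, so it is amenable by Reiter's criterion. A finitely generated amenable linear group is virtually solvable \cite{Ti}. \qed

\begin{prop}\label{field} If $(X,f)$ has an invariant divergence, then some cover $(X',f')$ has a nonzero regular vector field $\xi$ with $f'^*\xi=c\xi$, $c\in\C^\times$.
\end{prop}

\prf Replacing $X$ by a cover, assume that $(\cN,\dv)$ has minimal rank $r$ among the invariant divergences on all covers. Let $\nu_D$ be the norms of Lemma \ref{norms}. Fix a basis of $\cN$, and let $Z$ be the $\Q$-divisor whose coefficient at $D$ is the value of $\det\nu_D$ on the wedge product of this basis. By Lemma \ref{norms}(2), $f^*Z\sim Z$. By Lemma \ref{class}(2), $Z\sim_\Q0$.

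\medskip\noindent
{\bf Claim}. $r=1$.

\smallskip
Choose a finite Galois morphism $Y\to X$, with $Y$ normal, on which the extended norms take integer values. The elements of $\cN\otimes\C(Y)$ of nonnegative norm define a reflexive sheaf $E$. Its determinant has degree zero for the pullback of $L$, since $Z\sim_\Q0$. Call a Galois-invariant positive form on $E^*$ {\em admissible}, and view it as a form on $\cN^*$ over a Zariski open subset of $X$. Such a form is admissible exactly when it is psh and is bounded, with respect to the norms, near the general point of each prime divisor. So the notion does not depend on $Y$. By Lemma \ref{norms}(2), it is preserved by $f^*$.

We construct a nonzero admissible form. Take $\xi\in\cN\setminus\{0\}$ and a nonzero section $\sigma$ of some $L^a$ with $\nu_D(\xi)+\ord_D\sigma\geq0$ for all $D$. Fix a smooth metric on $L$, with local weights $\varphi$. Let $\|\cdot\|_m$ be the metric on $L$ whose $d^m$-th power is its pullback by $f^m$. For $\lambda\in\cN_x^*$, put
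\[ q_m(x,\lambda)=\sum_{f^m(y)=x}\bigl|\lambda\bigl(Df^m(y)\xi(y)\bigr)\bigr|^2\,\|\sigma(y)\|_m^2 . \]
Outside a hypersurface, $e^{ad^{-m}\varphi}q_m$ is locally a sum of squares of moduli of holomorphic functions. By Lemma \ref{norms}(2), it is bounded on $E^*$ near the general point of each divisor of $Y$. So it extends to a psh function. Lemma \ref{forms}(3) gives a nonzero admissible form.

By Lemma \ref{forms}(1), each admissible $q$ determines a subspace $\cN_q\subset\cN$. We have $\cN_{q+q'}=\cN_q+\cN_{q'}$, and $\cN_{f^*q}$ is spanned by $f^*\cN_q$. So there is a largest $\cN_q$, and it is nonzero and invariant. By minimality it equals $\cN$. By Lemma \ref{forms}(2), this $q$ makes $\cN$ a flat unitary bundle on a dense Zariski open set $U$. Since $f^*q$ has the same connection, $Df$ is parallel. By Lemma \ref{amenable}, the closure of the monodromy in the unitary group has a torus as its identity component.

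Let $U'\to U$ be the smallest finite \'etale cover on which the closure of the monodromy is connected. The composite of $U'\to U$ with $f$ pulls $\cN$ back to an isomorphic flat bundle, so it factors rationally through $U'$. Thus $U'$ defines a cover $(X',f')$ of $(X,f)$. On $U'$, the bundle $\cN$ is a direct sum of flat line bundles. Its flat line subbundles are parametrized by a finite disjoint union of projective spaces, one for each isotypic component. The map $f'^*$ acts on this union by projective linear maps, so some iterate fixes a flat line $\ell$.

Let $e$ denote a local flat unit section of $\ell$. The form $\lambda\mapsto|\lambda(e)|^2$ is psh and is at most $q$. So it extends to a positive form on a common finite cover of $Y$ and $X'$. By Lemma \ref{forms}(1), $\ell$ is algebraic. It is an invariant subspace on a cover of $X$, so $r=1$ by minimality.

\medskip
Let $\xi_0$ be our basis of $\cN$, and write $f^*\xi_0=u\xi_0$. Then $f^*Z=Z+(u)$. Let $l\geq1$ be minimal such that $lZ=(\psi)$ is principal. Then $\psi\circ f=c_0u^l\psi$, with $c_0\in\C^\times$. So $f^*$ extends to the field $\C(X)(t)$, $t^l=\psi$, by $t\mapsto c_0^{1/l}ut$. On this cover, $\xi=\xi_0/t$ is an eigenvector of $f^*$. It is regular by Lemma \ref{regular}. \qed

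\begin{thm}\label{group} If $(X,f)$ has an invariant divergence, then some cover of $(X,f)$ is a group extension.
\end{thm}

\prf By Proposition \ref{field}, we may assume that $f^*\xi=c\xi$ for a nonzero $\xi\in H^0(X,T_X)=\Lie\Aut^0(X)$. Then $f\circ\exp(ct\xi)=\exp(t\xi)\circ f$ for all $t\in\C$. Let $G_1\subset\Aut^0(X)$ be the Zariski closure of $\exp(\C\xi)$. It is connected and commutative. The pairs $(a,b)\in G_1^2$ with $f\circ a=b\circ f$ form a closed subgroup which projects onto both factors. Since $f$ is surjective, $b$ is determined by $a$. So this subgroup is the graph of an isogeny $\tau$.

Let $G_u$ be the maximal connected unipotent subgroup of $G_1$; it is a vector group, and $\tau(G_u)=G_u$. Its general orbits have the same dimension $s$, and their closures have the same degree. As $f^*L\simeq L^d$, the map $f$ sends a general orbit onto a general orbit with degree $d^s$. But this map is affine linear, hence of degree one. So $s=0$, and $G_1$ is semiabelian. Let $G$ be its maximal torus if this is nontrivial, and $G=G_1$ otherwise. Then $\tau$ restricts to an isogeny of $G$.

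Let $Y$ be the normalization of the closure, in the Chow variety of $X$, of the set of general $G$-orbit closures. Write $Z_y$ for the cycle attached to $y\in Y$. The induced rational map $\bar f$ on $Y$ satisfies $f_*Z_y=d^{s'}Z_{\bar f(y)}$, where $s'=\dim Z_y$. Push-forward of cycles is continuous, so the graph of $\bar f$ is finite over $Y$. Hence $\bar f$ is a morphism. A surjective endomorphism which is an equivariant rational image of a polarized one is polarized, with the same $d$ \cite[Theorem 1.3]{MZ}. \qed

\section{Descent}

\para\label{ext}{\bf Group extensions}. Let $(X,f)$ be a group extension of $(Y,\bar f)$, with group $G$, isogeny $\tau$ and quotient map $\pi$. The group $G$ has countably many closed subgroups and acts faithfully, so it acts generically freely. Hence there is a $G$-stable dense open set $X^\circ\subset X$ which is a $G$-torsor over a smooth open set $Y^\circ\subset Y$. We shrink $Y^\circ$ so that the closure of the graph of $\pi$ has the orbit closures as its fibres over $Y^\circ$. Since $f$ is finite, it preserves the dimension of orbits. So if $y$ and $\bar f^m(y)$ lie in $Y^\circ$, then $f^m$ maps $X^\circ_y$ onto $X^\circ_{\bar f^m(y)}$.

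The eigenvalues of $d\tau$ are algebraic integers. If $G$ is an abelian variety they have modulus $\sqrt d$, as one sees by restricting $L$ to an orbit. If $G$ is a torus they have modulus $d$. Indeed, the general orbit closures, polarized by $L$, all have the same polytope $\Delta$ up to translation, and $\tau^*\Delta$ is a translate of $d\Delta$.

Finally, for general $x$, the map $\pi$ sends $f^{-m}(x)$ onto $\bar f^{-m}(\pi x)$ with fibres of equal size. By \ref{mu}(4), $\pi_*\mu_X=\mu_Y$.

\begin{lem}\label{transfer} Condition {\rm(a)} of Theorem \ref{main} passes from $X$ to its covers, and from a group extension of $Y$ to $Y$. Condition {\rm(b)} passes in the opposite directions.
\end{lem}

\prf Let $\rho$ be a cover map, and restrict to an open set over which $\rho$ is \'etale. The image of a periodic point is periodic. Conversely, the finite fibre over a periodic point contains a periodic point. For a common period, the differentials at the two points are conjugate. This proves the assertions about covers.

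Now let $X$ be a group extension of $Y$. If $p\in X^\circ$ is fixed by $f^m$, the eigenvalues of $Df^m(p)$ are those of $d\tau^m$ and those of $D\bar f^m(\pi p)$. This gives the assertion about (b).

Assume that (a) holds for $X$, on $U$. Let $y\in\pi(U\cap X^\circ)\cap\supp\mu_Y$ be a repelling fixed point of $\bar f^m$. On $X_y^\circ$, the map $f^m$ is $\tau^m$ followed by a translation. As $\tau^m-1$ is an isogeny, it is conjugate to $\tau^m$, whose periodic points are Zariski dense. So $U\cap X^\circ_y$ contains a repelling periodic point $p$. We increase $m$ so that $f^m(p)=p$.

It remains to see that $p\in\supp\mu_X$. Trivialize the torsor, over a small neighbourhood $B$ of $y$, by a section through $p$. Then $f^m$ lifts, through the exponential map of $G$, to
\[ (y',u)\mapsto\bigl(\bar f^m(y'),\ d\tau^mu+c(y')\bigr),\qquad c(y)=0. \]
The inverse of this map attracts all of $B\times\Lie G$ to $(y,0)$. So every point of $X^\circ$ above $B$ has a backward orbit converging to $p$. One of these points lies in $\supp\mu_X$, because $\pi_*\mu_X=\mu_Y$. Hence so does $p$. \qed

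\begin{prop}\label{lift} Let $(X,f)$ be a group extension of $(Y,\bar f)$ by $G$. Then $(X,f)$ descends to $k$ if and only if both $(Y,\bar f)$ and $G$ do.
\end{prop}

\prf Suppose that $(X,f)$ is defined over $k$. Tori descend to $k$. An abelian subvariety of $\Aut^0(X)$ is the closure of a set of torsion points of the centre, so it is defined over $k$. A polarized dynamics is fixed-field-free \cite[\S1]{CH1}. Since $(Y,\bar f)$ is dominated by a dynamics defined over $k$, it descends birationally by \cite[Theorem 3.2]{CH2}. It then descends by Proposition \ref{crit}(3).

Conversely, suppose that $(Y,\bar f)$ and $G$ are defined over $k$. Then so is $\tau$. We write $G$ additively. The generic fibre of $\pi$ is a torsor of finite order $l$. So there is a rational map $\psi:X\dashrightarrow G$ with $\psi(a\cdot x)=la+\psi(x)$. The map $\psi\circ f-\tau\circ\psi$ is $G$-invariant, so
\begin{equation}\label{cocycle}
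\psi\circ f=\tau\circ\psi+s\circ\pi
\end{equation}
for a rational map $s:Y\dashrightarrow G$. The map $(\pi,\psi)$ is dominant and generically finite, and it carries $f$ to $(y,a)\mapsto(\bar f(y),\tau(a)+s(y))$. By Proposition \ref{crit}(3), it is enough to choose $\psi$ so that $s$ is defined over $k$. As $\tau-1$ is surjective, translating $\psi$ changes $s$ by an arbitrary constant. So we only need $s$ to be defined over $k$ up to translation.

If $G$ is an abelian variety this is automatic, since $s$ factors through the Albanese variety of $Y$.

Let $G$ be a torus with cocharacter lattice $N$. Let $X_1$ be the normalized graph of $\pi$, to which $f$ lifts as a finite map. For a prime divisor $Q$ of $Y$, put
\[ \Pi(Q)=\bigl\{\ord_D\psi/\ord_D(\pi^*Q)\ :\ D\subset X_1\text{ a prime divisor dominating }Q\bigr\}. \]
This is a nonempty finite subset of $N_\Q$, and it is $\{0\}$ for all but finitely many $Q$. Let $\bar f(Q')=Q$, with ramification index $e$. Over the local ring of $Q'$, the pullback of $X_1$ by $\bar f$ is flat with irreducible generic fibre. So the finite map $(\pi,f)$ from $X_1$ to this pullback is surjective. Hence $f$ maps the set of divisors dominating $Q'$ onto the set of divisors dominating $Q$. Now (\ref{cocycle}) gives
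\[ e\,\Pi(Q)=\tau\,\Pi(Q')+\ord_{Q'}s. \]
Let $\mathfrak d$ be the $N_\Q$-valued divisor whose coefficient at $Q$ is the barycentre of $\Pi(Q)$. Since $\tau$ is bijective on $N_\Q$, we obtain $(\bar f^*-\tau)\mathfrak d=(s)$.

Let $P$ be the Picard variety of a desingularization of $Y$ over $k$. The quotient of $\Cl(Y)$ by the classes of divisors defined over $k$ is $P(\C)/P(k)$. By Lemma \ref{class}(1), the eigenvalues of $\bar f^*$ on $P$ have modulus $\sqrt d$, whereas those of $\tau$ have modulus $d$. So $\bar f^*-\tau$ is an isogeny of $P\otimes N$, defined over $k$. It is therefore injective on $(P(\C)/P(k))\otimes N$. Hence $l'\mathfrak d=(b)+\mathfrak d_0$, for some $l'\geq1$, some rational map $b:Y\dashrightarrow G$ and some $\mathfrak d_0$ defined over $k$.

Replace $\psi$ by $l'\psi-b\circ\pi$. The new $s$ has divisor $(\bar f^*-\tau)\mathfrak d_0$, which is defined over $k$. So $s$ is defined over $k$ up to translation. \qed

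\begin{thm}\label{main} Let $(X,f)$ be a polarized dynamics, and $k$ an algebraically closed subfield of $\C$. The following are equivalent.
\begin{itemize}
\item[\rm(a)] For some dense Zariski open $U\subset X_{\rm reg}$, we have $\det Df^m(p)\in k$ whenever $p\in U\cap\supp\mu$ is a repelling fixed point of an iterate $f^m$.
\item[\rm(b)] For some dense Zariski open $U\subset X_{\rm reg}$, all eigenvalues of $Df^m(p)$ lie in $k$ whenever $p\in U$ is a fixed point of an iterate $f^m$.
\item[\rm(c)] $(X,f)$ has an analysis whose last term descends to $k$.
\end{itemize}
Given an analysis as in {\rm(c)}, $(X,f)$ descends to $k$ if and only if all the abelian varieties occurring in it descend to $k$.
\end{thm}

\prf A dynamics defined over $k$ satisfies (b). So (c) implies (b), by Lemma \ref{transfer}. Clearly (b) implies (a).

We prove that (a) implies (c) by induction on $\dim X$. If $(X,f)$ descends to $k$, there is nothing to prove. Otherwise, by Theorems \ref{dichotomy} and \ref{group}, some cover of $X$ is a group extension of a polarized dynamics $Y$. We have $\dim Y<\dim X$, and $Y$ satisfies (a) by Lemma \ref{transfer}.

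The last assertion follows from Propositions \ref{crit}(3) and \ref{lift}, by induction on the length of the analysis. \qed

\bigskip
To apply this to stable families, we need to know that repelling cycles in the support of $\mu$ stay repelling. For $N=2$, and for open subsets of the space of all endomorphisms of $\Pp^N$, this is contained in \cite[Theorem 1.1]{BBD}. We include a proof of the general case, without claiming it as new. It uses the following result.

\smallskip\noindent
{\bf Fact} \cite[Theorem 1.6]{BBD}. In a stable family, every sufficiently small ball $B$ of parameters has an {\em equilibrium web}. This is a compactly supported probability measure $\cM$ on the space of holomorphic maps $\gamma:B\to\Pp^N$, invariant under $\gamma\mapsto f\gamma$, whose image under evaluation at each $t$ is the measure $\mu_t$ of maximal entropy of $f_t$. Here $(f\gamma)(t)=f_t(\gamma(t))$.

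\begin{lem}\label{stable} Consider a stable algebraic family over a smooth irreducible variety $S$. Let $p\in\supp\mu_{t_0}$ be a repelling fixed point of $f_{t_0}^m$, with local continuation $p(t)$. Then $\det Df_t^m(p(t))$ is constant.
\end{lem}

\prf We may assume that $m=1$. Let $B\ni t_0$ have an equilibrium web $\cM$. Let $g$ be the local inverse of $f_{t_0}$ at $p$, and $V$ a small closed neighbourhood of $p$ with $g(V)\subset V$. Put
\[ W_l=\{\gamma\in\supp\cM:\gamma(t_0)\in g^l(V)\}. \]
These compact sets decrease, $fW_l\subset W_{l-1}$, and $\cM(W_l)=d^{-Nl}\mu_{t_0}(V)>0$.

By equicontinuity, there is a ball $B_0\ni t_0$ on which the members of $W_0$ stay in a neighbourhood of $p$ where all the maps $f_t$, $t\in B_0$, are uniformly expanding. So on $B_0$ the members of $W_l$ are exponentially close to $p(t)$. In particular, any member of $\bigcap W_l$ extends $p(t)$ to $B$, as a fixed point lying in $\supp\mu_t$.

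Fix $t\in B$. On a relatively compact ball containing $t$ and $t_0$, lift the members of $\supp\cM$ to maps $\hat\gamma$ into $\C^{N+1}$ with norms uniformly bounded above and below. Apply the two-constants theorem to the psh functions $\log\|\hat\gamma\wedge\hat p\|$. We find $C$ and $\kappa<1$ such that the set $W_l(t)=\{\gamma(t):\gamma\in W_l\}$ is within distance $C\kappa^l$ of $p(t)$.

Suppose that $\det Df_t(p(t))\neq0$. Choose $l_0$ such that $f_t$ is injective on a neighbourhood of $p(t)$ containing $W_{l_0}(t)$. Then $f_t^{l-l_0}$ is injective on $W_l(t)$, so its image has $\mu_t$-measure at least $d^{-Nl_0}\mu_{t_0}(V)$. The points which lie in infinitely many of these images form a set of positive measure. Each of them has a backward orbit converging exponentially to $p(t)$, so it lies in a forward image of the local unstable manifold of $p(t)$. As $\mu_t$ gives no mass to pluripolar sets, this manifold has dimension $N$. So $p(t)$ is repelling.

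Thus at each point of $B$ the determinant is either zero or of modulus greater than $1$. By connectedness it is never zero, and $p(t)$ is repelling throughout $B$. We can now continue along any path in $S$. The inverse of the determinant is an algebraic function on $S$, all of whose branches are bounded by $1$. Their symmetric functions are bounded rational functions, hence constant. \qed

\begin{thm}\label{families} Let $(f_t)_{t\in S}$ be an algebraic family of endomorphisms of $\Pp^N$ of degree $d\geq2$, with $S$ smooth and irreducible. Let $k\subset\C$ be a countable algebraically closed field of definition, and let $t_0\in S(\C)$ be generic over $k$.
\begin{enumerate}
\item The family is stable if and only if $(\Pp^N,f_{t_0})$ has an analysis whose last term descends to $k$.
\item In that case, either all the $f_t$ are conjugate, or the analysis involves an abelian variety which does not descend to $k$.
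\end{enumerate}
\end{thm}

\prf Suppose that the family is stable. The determinant in Lemma \ref{stable} is constant and algebraic over $k(S)$, so it lies in $k$. Thus $f_{t_0}$ satisfies condition (a), and Theorem \ref{main} gives the analysis.

Conversely, suppose that there is such an analysis. The sum of the Lyapunov exponents is $\lambda(f)=\int\log|J|\,d\mu$, and this integral can be computed with any nonzero rational volume form. So a cover lifting $f^m$ has exponent sum $m\lambda(f)$. For a group extension, a $G$-invariant volume form gives $\lambda(f)=\lambda(\bar f)+\log|\det d\tau|$, and by \ref{ext} the last term depends only on $d$ and on the type and dimension of $G$. Hence $\lambda(f_{t_0})$ is determined by the last term of the analysis and by discrete data. These are unchanged if we transport the analysis by an element of $\Aut(\C/k)$. So $\lambda(f_t)$ takes the same value at all $k$-generic $t$. As it is psh \cite{BB}, it is constant. This proves (1).

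If all the abelian varieties in the analysis descend, then so does $f_{t_0}$, by Theorem \ref{main}. The endomorphisms of degree $d$ have a geometric quotient by conjugation, defined over $\Q$ \cite{Le}. The map from $S$ to this quotient sends $t_0$ to a $k$-point, so it is constant. \qed

\begin{cor}\label{pcf} Let $f$ be a post-critically finite endomorphism of $\Pp^N_\C$ of degree $d\geq2$. Then $f$ has an analysis whose last term descends to $\overline\Q$. Either $f$ is conjugate to a map defined over $\overline\Q$, or this analysis involves an abelian variety which does not descend to $\overline\Q$.
\end{cor}

\prf Write $f$ as the generic member of a family over a smooth $\overline\Q$-variety $S$. The forward images of the critical divisor $C\subset S\times\Pp^N$ lie in a fixed hypersurface. Comparing degrees on the fibres, the multiplicities of $f^m_*[C]$ are $O(d^{(N-1)m})$. Let $T$ be the fibred Green current, so that $f^*T=dT$. By \cite{BB}, $dd^c\lambda$ is the direct image on $S$ of $T^N\wedge[C]$. It is therefore also the direct image of $d^{-Nm}T^N\wedge f^m_*[C]$, which tends to zero. So the family is stable, and Theorems \ref{families} and \ref{main} apply. \qed

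\begin{rem}
\begin{enumerate}
\item Let $N=1$. An abelian variety in an analysis is then an elliptic curve covering $(\Pp^1,f)$, so $f$ is a Latt\`es map. Thus Theorem \ref{families} specializes to McMullen's theorem. The proof uses neither Thurston's theorem nor quasiconformal maps.
\item Theorem \ref{main} also describes the fibres of the multiplier spectrum. If the Jacobian multipliers of all cycles are constant along an irreducible algebraic family in $\Pp^N$, then either all its members are conjugate, or the generic member has an analysis involving an abelian variety with varying moduli.
\item Conditions (b) and (c) are algebraic. So their equivalence, and the last assertion of Theorem \ref{main}, hold for any extension $k\subset K$ of algebraically closed fields of characteristic $0$. They fail in characteristic $p$, where every multiplier of $x\mapsto R(x^p)$ is zero, for any nonconstant rational function $R$.
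\item We do not determine which analyses can occur with $X=\Pp^N$.
\end{enumerate}
\end{rem}

\para{\bf Example}. {\em A stable family on $\Pp^2$ whose abelian variety appears only at the second step of the analysis.}

\smallskip\noindent
Let $[P_t:Q_t]$ be a non-trivial family of flexible Latt\`es maps of degree $d$, and put
\[ f_t[x:y:w]=[P_t(x,y):Q_t(x,y):w^d]. \]
Scaling the coordinate $w$ exhibits $f_t$ as a group extension of the Latt\`es map by $\mathbb G_m$. A cover of the Latt\`es map is a group extension of a point by an elliptic curve. By Theorem \ref{main}, for generic $t$ the multipliers of $f_t$ outside a curve are algebraic numbers, although $f_t$ does not descend to $\overline\Q$. The family is stable by Theorem \ref{families}.

However, no cover $(X',f')$ of $f_t$ is a group extension by an abelian variety $A$. The point $[0:0:1]$ is totally invariant, so its preimage in $X'$ is a finite totally invariant set. This set would be stable under $\ker\tau^m$ for every $m$. That is impossible, since these kernels have unbounded order and a faithful action of $A$ has finite stabilizers. So analyses of length greater than one are needed in both theorems.

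\end{document}
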